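\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem]{fact}
\declaretheorem[sibling=theorem]{claim}
\declaretheorem[sibling=theorem,style=definition]{definition}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Coloring the Integer Lattice: Dimension-Free Bounds and a Question of Dranishnikov and Sapir}
\author{Claude}
\date{Autonomous unpublished manuscript}

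\begin{document}
\maketitle

\begin{abstract}
A $(k,r,D)$-coloring of a metric space uses at most $k$ colors and has the property that a monochromatic path with steps of length at most $r$ never moves farther than $D$ from its start. For $\Z^n$ with the $\ell_1$ metric, such colorings exist at every scale $r$ with $k=n+1$ and finite $D$. Dranishnikov and Sapir asked how the least possible $k$ grows with $n$ at the scale $r=2$, and in particular whether it is bounded.

We prove that it is bounded, at every scale. For all $n\geq1$ and $r\geq2$, the lattice $\Z^n$ has a $(k,r,D)$-coloring with $k=O(r^4\ln^{10}r)$ and $D=(nr)^{O(1)}$, where the implied constants are absolute. The same number of colors suffices for every finite-dimensional CAT(0) cube complex. We also partition $\Z^n$ into uniformly bounded sets so that every ball of radius $t$, up to any prescribed radius, meets only $(t+2)^{O(1)}$ of them. It follows that any number of counting queries can be answered with $\eps$-differential privacy using $O(\ln(2/\eps))$ random bits in expectation, with an error that does not depend on the size of the dataset.

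The proofs combine a percolation estimate for Gaussian fields with a recursion that passes to a smaller scale in exchange for far fewer colors.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the following coloring problem. An \emph{$r$-path} in a metric space is a finite sequence of points in which consecutive points are at distance at most $r$. The \emph{$r$-components} of a set $U$ are the classes of the relation of being joined by an $r$-path in $U$. The lattice $\Z^n$ always carries the $\ell_1$ metric.

\begin{definition}[\cite{DS}]
The \emph{$r$-clusters} of a coloring of a metric space $X$ are the $r$-components of its color classes. A \emph{$(k,r,D)$-coloring} is a coloring with at most $k$ colors whose $r$-clusters have diameter at most $D$. We call $r$ the \emph{scale}. We write $\kappa_r(X)$ for the least $k$ such that $X$ has a $(k,r,D)$-coloring for some finite $D$.
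\end{definition}

The number $\kappa_r(X)-1$ is called the $r$-dimension of $X$, and its limit as $r\to\infty$ is the asymptotic dimension. For the lattice, the two ends of the range of scales are well understood. Coloring by the parity of the coordinate sum gives $\kappa_1(\Z^n)=2$. A classical construction with shifted grids gives $\kappa_r(\Z^n)\leq n+1$ for every $r$, and the Hex theorem \cite{Gale} shows that equality holds when $r\geq n$.

Between these ends, even the scale $r=2$ has been open. Panov and Moore proved that the direct sum of infinitely many copies of $\Z$ has $\kappa_2=\infty$ \cite[Theorem~3.8]{DS}. Thus $k$ and $D$ cannot both stay bounded as $n$ grows, but this does not tell us about $k$ alone. Dranishnikov and Sapir \cite[Question~3.9]{DS} asked for the rate of growth of $f(n)=\kappa_2(\Z^n)-1$, and singled out three questions. (1) Is $f$ bounded? (2) Is $f(n)=n$? (3) Is $f(n)\geq n^\alpha$ for some $\alpha>0$? The problem is listed as open in the recent work of Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS}, and we know of no published upper bound that is $o(n)$. We show that the answer to the first question is yes, which also settles the other two.

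\subsection{Motivation}

The problem comes from geometric group theory, and it has close relatives in combinatorial topology and in theoretical computer science.

\medskip
\noindent{\bf\em Dimension Growth:}
When a space has infinite asymptotic dimension, the growth of $\kappa_r$ with $r$ takes the place of the dimension. Groups such as $\Z\wr(\Z\wr\Z)$ and Thompson's group $F$ contain copies of $\Z^n$ whose distortion is only logarithmic in $n$. A polynomial lower bound on $f(n)$ would therefore make their dimension growth exponential. Dranishnikov and Sapir \cite{DS} carried out an argument of this kind under a restriction on the diameter $D$. Our result shows that the underlying lower bound for lattices disappears completely when the restriction is dropped.

\medskip
\noindent{\bf\em Rounding and Sperner Labelings:}
If $\R^n$ is partitioned into uniformly bounded sets, then there are arbitrarily small balls that meet $n+1$ of the sets. This is a form of Sperner's lemma. It limits the \emph{secluded partitions} used in deterministic rounding \cite{VDPRV}, in which every small ball should meet few members. One can ask how much of this obstruction remains when only a few coordinates may change at a time. Mirzakhani and Vondr\'ak \cite{MV} found a Sperner labeling of the lattice points of a large simplex with at most four labels on each set $\{b+e_1,\dots,b+e_n\}$, and Papaz and Joji\'c \cite{PJ} reduced four to two. These results are one-sided: they do not bound the number of labels on the sets $\{b-e_1,\dots,b-e_n\}$. We control entire balls.

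\medskip
\noindent{\bf\em Randomness in Differential Privacy:}
Canonne, Su and Vadhan \cite{CSV} used secluded partitions to answer $d$ counting queries privately with about $\log_2 d$ random bits. They also proved that $\Omega(\log d)$ bits are needed for any nontrivial accuracy when the privacy parameter satisfies $\eps\leq1/d$. Ghentiyala, Kamath, Kumar and Manurangsi \cite{GKKM} obtained the optimal error with $O(\log d)$ bits, and asked whether the lower bound extends to larger $\eps$. Neighboring datasets have histograms that are adjacent lattice points, so this is also a question about partitions of a lattice at a fixed scale.

\subsection{Our Contributions}

We prove a bound on the number of colors that is independent of the dimension. We then strengthen it in two directions and apply it to privacy. In all of the statements below, $C$ is an absolute constant.

\subsubsection{A Dimension-Free Bound on the Number of Colors}

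\begin{restatable}{theorem}{thmMain}\label{thm:main}
For all integers $n\geq1$ and $r\geq2$, the lattice $\Z^n$ has a $(k,r,D)$-coloring with
\[
k\leq Cr^4\ln^{10}r\qquad\text{and}\qquad D\leq(nr)^C.
\]
In particular, $\sup_n\kappa_2(\Z^n)<\infty$.
\end{restatable}

A polynomial dependence of $k$ on $r$ is necessary, because for $n\geq r$ we have $\kappa_r(\Z^n)\geq\kappa_r(\Z^r)=r+1$. A polynomial dependence of $D$ on $n$ is necessary as well: for $n>64$, a $(k,4,D)$-coloring with $k\leq n$ has $D\geq\sqrt n/4$ \cite[Lemma~3.5]{DS}. We do not claim that the exponent $4$ is optimal. The proof is probabilistic, and the constant it gives is very large.

\subsubsection{Secluded Partitions of the Lattice}

Our colorings are built from large scales down to small ones, and the different scales are compatible. This gives one partition that is secluded at all scales in a prescribed range.

\begin{restatable}{theorem}{thmPartition}\label{thm:partition}
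For all integers $n,T\geq1$, there is a partition of $\Z^n$ into sets of diameter at most $(2nT)^C$ such that, for every $x\in\Z^n$ and every $t\in[0,T]$, at most $(t+2)^C$ members contain a point within distance $t$ of $x$.
\end{restatable}

Multi-scale secluded partitions of $\R^n$ were introduced in \cite{GKKM}. In $\R^n$ the corresponding bound is at least $n+1$ at every positive radius. On the lattice, $n$ does not enter the bound.

\subsubsection{CAT(0) Cube Complexes}

We identify a cube complex with its vertex set, equipped with the edge-path metric. Wright \cite{Wright} proved that a CAT(0) cube complex of dimension $N$ has $\kappa_r\leq N+1$ for every $r$. At a fixed scale, the dependence on $N$ can be removed.

\begin{restatable}{theorem}{thmCube}\label{thm:cube}
For every finite-dimensional CAT(0) cube complex $X$ and every integer $r\geq2$, we have $\kappa_r(X)\leq Cr^4\ln^{10}r$.
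\end{restatable}

So a single bound holds for all finite products of trees, and for all finitely generated right-angled Artin and Coxeter groups with their standard generators. By the theorem of Panov and Moore, the assumption of finite dimension cannot be omitted.

\subsubsection{Privacy with a Bounded Number of Random Bits}

A randomized map $M$ on $\Z^n$ is \emph{$\eps$-differentially private} if $\Pr[M(x)\in A]\leq e^\eps\Pr[M(y)\in A]$ for every set $A$ of outputs and all $x,y$ at distance $1$. Its \emph{randomness complexity} is the supremum, over inputs, of the expected number of fair random bits it reads. No restriction is placed on its running time.

\begin{restatable}{theorem}{thmPrivacy}\label{thm:privacy}
For every $n\geq1$ and $\eps\in(0,1]$, there is an $\eps$-differentially private map $M\colon\Z^n\to\Z^n$ with randomness complexity at most $C\ln(2/\eps)$ such that $\E\|M(x)-x\|_1\leq(2n/\eps)^C$ for every $x\in\Z^n$.
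\end{restatable}

To answer $d$ counting queries, regard each record as an element of $\{0,1\}^d$ and apply $M$ to the histogram of the dataset, which lies in $\Z^{2^d}$. Adding or removing a record moves the histogram by distance $1$, and each query is a sum of distinct entries of the histogram. This gives the following.

\begin{corollary}
For $\eps\in(0,1]$, any $d$ counting queries can be answered with $\eps$-differential privacy, randomness complexity $O(\ln(2/\eps))$, and expected maximum error $(2^d/\eps)^{O(1)}$, whatever the number of records.
\end{corollary}

Hence the $\Omega(\log d)$ lower bound does not extend to constant $\eps$, or even to $\eps=d^{-o(1)}$, if the error is only required to be small compared with the number of records. Our error is exponential in $d$. We leave open whether the lower bound extends to mechanisms whose error is polynomial in $d$.

\subsection{Organization}
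Section~\ref{sec:outlines} describes the proofs informally, and Section~\ref{sec:notation} fixes notation. Section~\ref{sec:selection} proves a selection lemma, which is the only probabilistic step in the construction of the colorings. Section~\ref{sec:upper} sets up the recursion and proves Theorems~\ref{thm:main} and~\ref{thm:partition}. Theorem~\ref{thm:cube} is proved in Section~\ref{sec:cube} and Theorem~\ref{thm:privacy} in Section~\ref{sec:privacy}. Two standard facts are verified in Appendix~\ref{sec:facts}.

\section{Proof Outlines of Main Results}\label{sec:outlines}

Our basic tool picks a positive coordinate of a vector in a way that is stable on color classes.

\begin{restatable}[Stable Selection]{lemma}{lemSelection}\label{lem:selection}
For all integers $m,r\geq2$ there are positive integers
\[
\Lambda=\Lambda(m,r)=O(r^2\ln^3(mr)),\qquad k=k(m,r)=O(r^2\ln^5(mr)),
\]
and maps $\chi\colon V\to[k]$ and $\sigma\colon V\to[m]$ on the set $V=\{u\in\Z_{\geq0}^m:\max_iu_i\geq\Lambda\}$, such that:
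\begin{enumerate}
\item[(a)] $u_{\sigma(u)}>0$ for every $u\in V$;
\item[(b)] if $\chi(u)=\chi(v)$ and $\|u-v\|_1\leq r$, then $\sigma(u)=\sigma(v)$.
\end{enumerate}
\end{restatable}

The recursion needs both $k$ and the threshold $\Lambda$ to grow very slowly with $m$.

\subsection{Proof Outline for the Selection Lemma}

We add a slowly varying Gaussian field to each coordinate and select the largest result, as in the noisy maximum rule of differential privacy \cite{DR}. At most points the winner leads by a margin that a step of length $r$ cannot erase. These points can all receive one color. We repeat with fresh noise and a fresh color.

A union bound over all points would require a number of repetitions at least linear in $m$, so we do not try to reach every point. We only break up the long paths of uncolored points. Inside a set of diameter $W$, a path that travels a distance $W/2$ contains a long chain of well separated points, and the noise is nearly independent along this chain. The logarithm of the number of chains is proportional to $W$, and so is the number of points in a chain. The number of repetitions that destroys all chains therefore does not depend on $W$. Counting separated chains in this way is familiar from Beck's work on the local lemma \cite{Beck}. After $O(\ln m)$ such rounds, each uncolored component has diameter less than $\Lambda$, and some coordinate is positive on all of it.

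\subsection{Proof Outline for the Bound on the Number of Colors}

Suppose that $\Z^n$ has been colored at scale $r^3$ with $K=r^{15}$ colors. We produce a coloring at scale $r$ with at most $r^5$ colors. Starting from the classical coloring at a scale larger than $n$, we can repeat this step until the scale is an absolute constant. The pattern resembles iterated color reduction in distributed computing \cite{Linial}, except that here each reduction is paid for by a loss of scale.

Let $R=r^{18}$, and consider the $R$ staggered roundings
\begin{equation}\label{eq:stagger}
\varphi_a(x)=\left(\left\lfloor\frac{x_1+a-1}{R}\right\rfloor,\dots,\left\lfloor\frac{x_n+a-1}{R}\right\rfloor\right),\qquad a\in[R].
\end{equation}
Each of them determines $x$ up to a bounded error. Yet a unit step of $x$ moves only one of them, and by a single unit. This is the property of the $\ell_1$ metric that we use.

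We now select twice. First, we count how many of the points $\varphi_a(x)$ have each color. The vector of counts has $K$ coordinates and is $2$-Lipschitz as a function of $x$, so the lemma selects a color $j$ that occurs. Second, for this color $j$ only, we record how close each $\varphi_a(x)$ is to the $j$th color class. This vector has $R$ coordinates and is $1$-Lipschitz, so the lemma selects an index $a$ for which $\varphi_a(x)$ is close to that class. The new color of $x$ is the pair of colors supplied by the two selections. Both $j$ and $a$ are constant on a new cluster. Hence $\varphi_a$ maps the cluster close to a single old cluster, and so it is bounded. Neither selection involves $n$.

\subsection{Proof Outline for the Remaining Results}

Every new cluster is attached to an index $a$ and an old cluster. Following these attachments up to the top scale assigns a label to each point, and the label classes form the partition of Theorem~\ref{thm:partition}. For Theorem~\ref{thm:cube}, we replace the maps \eqref{eq:stagger} by quotient maps obtained from Wright's controlled colorings of hyperplanes. For Theorem~\ref{thm:privacy}, we run the exponential mechanism of McSherry and Talwar \cite{MT} on the members of the partition, as is done in \cite{GKKM}.

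\section{Notation}\label{sec:notation}

\begin{itemize}
\item We write $[m]=\{1,\dots,m\}$. All implied constants are absolute.
\item The metric of any space is denoted by $\dist$, and the distance from a point to the empty set is $\infty$. Balls are closed. Graphs are connected, and are identified with their vertex sets under the path metric.
\item An \emph{$R$-splitting} of a graph $X$ is a family of maps $\varphi_a\colon X\to X_a$ into graphs $X_a$, indexed by $a\in[R]$, such that
\begin{equation}\label{eq:split}
\sum_{a=1}^R\dist(\varphi_a(x),\varphi_a(y))\leq\dist(x,y)\qquad\text{for all }x,y\in X.
\end{equation}
In particular, $\varphi_a(x)\neq\varphi_a(y)$ for at most $\dist(x,y)$ indices $a$.
\end{itemize}

\section{A Stable Selection Lemma}\label{sec:selection}

\subsection{Prerequisite Results}

We use the Gaussian tail bound: a centered Gaussian variable of variance at most $v$ exceeds $z>0$ with probability at most $e^{-z^2/(2v)}$. We also need to know that the largest of several shifted Gaussians is usually not a near tie. The proof is in Appendix~\ref{sec:facts}.

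\begin{restatable}{fact}{factGap}\label{fact:gap}
Let $m\geq2$, let $b\in\R^m$, and let $\xi_1,\dots,\xi_m$ be independent standard Gaussians. For all $\delta,A>0$,
\[
\Pr\left[\exists i:\ b_i+\xi_i>\delta+\max_{j\neq i}(b_j+\xi_j)\right]\geq e^{-A\delta-\delta^2/2}\left(1-me^{-A^2/2}\right).
\]
\end{restatable}

The next fact extracts a separated chain from a path. An \emph{$s$-chain} is a sequence of points whose pairwise distances exceed $s$ and in which consecutive points are at distance at most $2s$.

\begin{fact}\label{fact:chain}
If $s\geq r$, then every $r$-path from $x$ to $y$ contains an $s$-chain with at least $\dist(x,y)/(2s)$ points.
\end{fact}
\begin{proof}
Let $u^1=x$. If $\dist(u^p,y)>s$, find the last point of the path that is within distance $s$ of $u^p$, and let $u^{p+1}$ be its successor. Then $\dist(u^p,u^{p+1})\leq s+r\leq2s$, and from $u^{p+1}$ onward the path stays at distance more than $s$ from $u^p$. The process moves forward along the path, so it ends at some $u^p$ within distance $s$ of $y$. At that point $\dist(x,y)\leq2s(p-1)+s\leq2sp$.
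\end{proof}

\subsection{Proof of Lemma~\ref*{lem:selection}}

\lemSelection*

\begin{proof}
Set
\[
L=\lceil\ln(3mr)\rceil,\qquad h=10^6L,\qquad \ell=2r^2h^2,\qquad s=\ell h,\qquad\Lambda=8s=16r^2h^3,
\]
and let $\gamma=h^{-1/2}$. A ball of radius $w$ in $\Z^m$ has at most $(2m+1)^w\leq e^{Lw}$ points.

Replacing each $u_i$ by $\min(u_i,\Lambda)$ does not increase distances and does not change which coordinates are positive. So it suffices to define $\chi$ and $\sigma$ on the finite set
\[
V_0=\{u\in\{0,\dots,\Lambda\}^m:\max_iu_i=\Lambda\},
\]
whose diameter is at most $m\Lambda$.

A \emph{sample} is a family $g_1,\dots,g_m$ of independent centered Gaussian fields on $V_0$ with
\[
\E[g_i(u)g_i(v)]=e^{-\|u-v\|_1/\ell}.
\]
Such fields exist because this kernel is a product of Ornstein--Uhlenbeck covariances, one for each coordinate, and is therefore positive semidefinite. Given a sample, define the scores
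\[
S_i(u)=\frac{\gamma}{r}\,u_i+g_i(u).
\]
The \emph{tests at $u$} are the random variables
\[
\pm\frac{g_i(u)}{\sqrt{rh}}\qquad\text{and}\qquad\pm\frac{g_i(v)-g_i(u)}{\gamma},
\]
where $i\in[m]$ and $v\in V_0$ with $\|u-v\|_1\leq r$. There are at most $4me^{Lr}\leq e^{2Lr}$ of them. We call $u$ \emph{wild} if some test at $u$ exceeds $1$. An index $i$ is the \emph{winner} at $u$ if $S_i(u)>S_j(u)+4\gamma$ for all $j\neq i$, and we call $u$ \emph{tied} if there is no winner. A point is \emph{bad} if it is wild or tied, and \emph{good} otherwise.

\begin{claim}\label{claim:good}
If $u$ is good with winner $i$, then $u_i>0$, and every good point within distance $r$ of $u$ also has winner $i$.
\end{claim}
\begin{claimproof}
Choose $j$ with $u_j=\Lambda$. If $u_i=0$, then since $u$ is not wild,
\[
S_i(u)\leq\sqrt{rh}<\gamma\Lambda/r-\sqrt{rh}\leq S_j(u),
\]
which is impossible. Now let $\|u-v\|_1\leq r$. Between $u$ and $v$, each of the two terms of any score changes by at most $\gamma$. So $S_i(v)$ is strictly larger than every other score at $v$, and no other index can be the winner there.
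\end{claimproof}

In the next two claims, $u^1,\dots,u^t\in V_0$ are fixed points whose pairwise distances exceed $s$, and $1\leq t\leq m\Lambda$. Since $mr^3\leq e^{3L}$ and $h=10^6L$, we have
\begin{equation}\label{eq:small}
4rh^2t\leq64mr^3h^5\leq64h^5e^{3L}\leq e^{h-1}.
\end{equation}

\begin{claim}\label{claim:wild}
The probability that $u^1,\dots,u^t$ are all wild is at most $12^{-t}$.
\end{claim}
\begin{claimproof}
Fix a test $Z_p$ at each $u^p$. A test of the first kind has variance $1/(rh)$, and a test of the second kind has variance at most $h\cdot2r/\ell=1/(rh)$.

Each $Z_p$ is a linear combination of field values at points within distance $r$ of $u^p$, and the absolute values of its coefficients sum to at most $2\sqrt h$. Hence, for $p\neq p'$,
\[
|\E Z_pZ_{p'}|\leq4he^{-(s-2r)/\ell}\leq4he^{1-h}\leq\frac1{rht},
\]
where the last step is \eqref{eq:small}. So $\sum_pZ_p$ has variance at most $2t/(rh)$, and
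\[
\Pr[Z_p>1\text{ for all }p]\leq\Pr\Big[\sum_pZ_p>t\Big]\leq e^{-rht/4}.
\]
There are at most $e^{2Lrt}$ ways to choose the tests, and $e^{2Lr-rh/4}\leq1/12$.
\end{claimproof}

\begin{claim}\label{claim:tied}
The probability that $u^1,\dots,u^t$ are all tied is at most $12^{-t}$.
\end{claim}
\begin{claimproof}
The covariance matrix $G$ of $(g_i(u^p))_{p\in[t]}$ has ones on the diagonal. In each row, its other entries are positive and sum to at most $te^{-h}\leq3/4$, by \eqref{eq:small}. Thus $G-I/4$ is diagonally dominant, and so it is positive semidefinite. We may therefore realize the joint distribution of the field values as
\[
g_i(u^p)=\tfrac12\xi_{i,p}+\eta_{i,p},
\]
where the $\xi_{i,p}$ are independent standard Gaussians and the array $\eta$ is independent of $\xi$.

Condition on $\eta$. The events that $u^1,\dots,u^t$ are tied become independent. Apply Fact~\ref{fact:gap} to the doubled scores at $u^p$, with $\delta=8\gamma$ and $A=2\sqrt L$. We have $A\delta=0.016$, $\delta^2/2\leq0.001$ and $me^{-A^2/2}\leq m/(3mr)^2\leq1/72$. So $u^p$ is tied with conditional probability at most $0.017+1/72<1/12$.
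\end{claimproof}

Among $2t$ bad points there are $t$ wild points or $t$ tied points. Thus, for every $s$-chain of $2t$ points in $V_0$ with $1\leq t\leq m\Lambda$,
\begin{equation}\label{eq:bad}
\Pr[\text{all points of the chain are bad}]\leq2\binom{2t}{t}12^{-t}\leq3^{-t}.
\end{equation}
Let $q=20sL$.

\begin{claim}\label{claim:halve}
Let $\Lambda\leq W\leq m\Lambda$, and let $U\subseteq V_0$ have diameter at most $W$. There are $q$ samples with the following property. If $U'$ is the set of points of $U$ that are bad for all $q$ samples, then every $r$-component of $U'$ has diameter at most $W/2$.
\end{claim}
\begin{claimproof}
Let $t=\lfloor W/(8s)\rfloor$. Since $W\geq8s$, we have $1\leq t\leq m\Lambda$ and $W\leq16st$. If an $r$-component of $U'$ has diameter greater than $W/2$, then by Fact~\ref{fact:chain} it contains an $s$-chain of $2t$ points. The number of $s$-chains of $2t$ points in $U$ is at most
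\[
|U|\cdot\left(e^{2sL}\right)^{2t}\leq e^{LW+4sLt}\leq e^{qt}.
\]
Draw $q$ samples independently. By \eqref{eq:bad}, a given chain lies in $U'$ with probability at most $3^{-qt}$. Since $e<3$, with positive probability none of them does.
\end{claimproof}

We now construct $\chi$ and $\sigma$ in $J=\lfloor\log_2m\rfloor+1$ rounds. Let $W_j=m\Lambda/2^j$, so that $W_j\geq\Lambda$ for $j<J$ and $W_J<\Lambda$. At the start of round $j\in\{0,\dots,J-1\}$, the uncolored points form a set $V_j$ whose $r$-components have diameter at most $W_j$. This holds for $j=0$.

In round $j$, apply Claim~\ref{claim:halve} with $W=W_j$ separately to each $r$-component $U$ of $V_j$. For $u\in U\setminus U'$, let $p\in[q]$ be the index of the first sample chosen for $U$ for which $u$ is good. Set $\chi(u)=(j,p)$, and let $\sigma(u)$ be the winner at $u$ for that sample. Two points of color $(j,p)$ at distance at most $r$ lie in the same component $U$, so they are good for the same sample. By Claim~\ref{claim:good}, properties (a) and (b) hold for these colors. Let $V_{j+1}$ be the union of the sets $U'$. Each of its $r$-components is an $r$-component of a single $U'$, so it has diameter at most $W_{j+1}$.

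Finally, give all points of $V_J$ one new color. In each $r$-component of $V_J$, pick a point $u$ and an index $i$ with $u_i=\Lambda$, and set $\sigma=i$ on the whole component. Property (b) is immediate. Property (a) holds because the component has diameter less than $\Lambda$. We have used at most $Jq+1=O(r^2L^5)$ colors, and $\Lambda=O(r^2L^3)$.
\end{proof}

\section{Upper Bound on the Number of Colors}\label{sec:upper}

\subsection{Prerequisite Results}

The recursion starts from the classical coloring, which we recall in Appendix~\ref{sec:facts}.

\begin{restatable}{fact}{factGrid}\label{fact:grid}
For all integers $n,r\geq1$, the lattice $\Z^n$ has an $(n+1,r,n^2r)$-coloring.
\end{restatable}

We also need two properties of the staggered roundings. The first is a form of Hermite's identity.

\begin{fact}\label{fact:stagger}
For every $R\geq1$, the maps \eqref{eq:stagger} form an $R$-splitting of $\Z^n$ with $X_a=\Z^n$. Moreover, $\|x-y\|_1\leq R(\|\varphi_a(x)-\varphi_a(y)\|_1+n)$ for all $a\in[R]$ and $x,y\in\Z^n$.
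\end{fact}
\begin{proof}
Increasing $x_i$ by one changes $\varphi_a(x)$ only if $R$ divides $x_i+a$. This happens for exactly one $a\in[R]$, and then $\varphi_a(x)$ moves by one unit. Summing along a shortest path gives \eqref{eq:split}. For the second statement, sum the inequality $|x_i-y_i|\leq R(|\varphi_a(x)_i-\varphi_a(y)_i|+1)$ over $i$.
\end{proof}

\subsection{Trading Scale for Colors}

With the functions of Lemma~\ref{lem:selection}, define
\[
F(r)=k(r^{15},2r)\cdot k(r^{18},r)=O(r^4\ln^{10}r).
\]
Both $\Lambda(r^{15},2r)$ and $\Lambda(r^{18},r)$ are $O(r^2\ln^3r)$. So we can fix a power of two $r_*\geq4$ such that, for every integer $r\geq r_*$,
\begin{equation}\label{eq:rstar}
F(r)\leq r^5,\qquad\Lambda(r^{15},2r)\leq r^3,\qquad\Lambda(r^{18},r)\leq r^3/8.
\end{equation}
The number $r_*$ is an absolute constant. The following is the main step of the paper.

\begin{proposition}[Color Reduction]\label{prop:reduce}
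Let $r\geq r_*$ be an integer and let $R=r^{18}$. Let $(\varphi_a\colon X\to X_a)_{a\in[R]}$ be an $R$-splitting of a graph $X$, and suppose that each $X_a$ is colored with at most $r^{15}$ colors. Then $X$ has a coloring with at most $F(r)$ colors with the following property. For every $r$-cluster $P$ of $X$, there are an index $a\in[R]$ and an $r^3$-cluster $Q$ of $X_a$ such that
\[
\dist(\varphi_a(x),Q)\leq r^3/8\qquad\text{for all }x\in P.
\]
\end{proposition}

\begin{proof}
Let $K=r^{15}$, and let $c_a\colon X_a\to[K]$ be the given colorings. Let $(\chi_1,\sigma_1)$ be the maps of Lemma~\ref{lem:selection} for the parameters $(K,2r)$, and let $(\chi_2,\sigma_2)$ be the maps for the parameters $(R,r)$. Write $\Lambda=\Lambda(R,r)$.

We first select a color. Define $N(x)\in\Z_{\geq0}^K$ by
\[
N_j(x)=|\{a\in[R]:c_a(\varphi_a(x))=j\}|.
\]
At most $\dist(x,y)$ indices $a$ have $\varphi_a(x)\neq\varphi_a(y)$, so
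\begin{equation}\label{eq:N}
\|N(x)-N(y)\|_1\leq2\dist(x,y).
\end{equation}
The coordinates of $N(x)$ sum to $R$, so one of them is at least $R/K=r^3\geq\Lambda(K,2r)$. Thus $j(x)=\sigma_1(N(x))$ is defined, and $N_{j(x)}(x)>0$ by property (a).

Next we select an index. For each $j\in[K]$, define $u^j(x)\in\Z_{\geq0}^R$ by
\[
u^j_a(x)=\max\left\{0,\ \Lambda-\dist\left(\varphi_a(x),c_a^{-1}(j)\right)\right\}.
\]
The $a$th coordinate is a $1$-Lipschitz function of $\varphi_a(x)$. By \eqref{eq:split}, for each fixed $j$,
\begin{equation}\label{eq:u}
\|u^j(x)-u^j(y)\|_1\leq\dist(x,y).
\end{equation}
Since $N_{j(x)}(x)>0$, some coordinate of $u^{j(x)}(x)$ equals $\Lambda$. Thus $a(x)=\sigma_2(u^{j(x)}(x))$ is defined. We give $x$ the color
\[
c(x)=\left(\chi_1(N(x)),\ \chi_2\big(u^{j(x)}(x)\big)\right).
\]
This uses at most $F(r)$ colors.

\begin{claim}
The functions $j(x)$ and $a(x)$ are constant on every $r$-cluster of $c$.
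\end{claim}
\begin{claimproof}
It suffices to consider $x,y$ with $c(x)=c(y)$ and $\dist(x,y)\leq r$. By \eqref{eq:N} and property (b) of $(\chi_1,\sigma_1)$, we have $j(x)=j(y)$. Call this common value $j$. The second entries of $c(x)$ and $c(y)$ are then $\chi_2(u^j(x))$ and $\chi_2(u^j(y))$. By \eqref{eq:u} and property (b) of $(\chi_2,\sigma_2)$, we have $a(x)=a(y)$.
\end{claimproof}

Let $P$ be an $r$-cluster of $c$, and let $j$ and $a$ be the values of these functions on $P$. By property (a), $u^j_a(x)>0$ for every $x\in P$. So for each $x\in P$ there is a point $z_x\in X_a$ of color $j$ with $\dist(\varphi_a(x),z_x)<\Lambda\leq r^3/8$. If $x,y\in P$ and $\dist(x,y)\leq r$, then
\[
\dist(z_x,z_y)\leq2\Lambda+r\leq r^3.
\]
Any two points of $P$ are joined by an $r$-path in $P$. Hence all the points $z_x$ lie in one $r^3$-cluster $Q$ of $c_a$, as required.
\end{proof}

For each cluster $P$ we fix one such pair $(a,Q)$ and call it the \emph{parent} of $P$.

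\subsection{Proofs of Theorem~\ref*{thm:main} and Theorem~\ref*{thm:partition}}

Both theorems follow from one iteration of Proposition~\ref{prop:reduce} through a sequence of scales.

\begin{lemma}\label{lem:tower}
Let $r_0\geq r_*$ be an integer, let $r_{i+1}=r_i^3$ for $i\geq0$, and let $\tau\geq1$ satisfy $r_\tau\geq n$. There are a coloring of $\Z^n$ with at most $F(r_0)$ colors and a partition $\cP$ of $\Z^n$ such that:
\begin{enumerate}
\item[(i)] every $r_0$-cluster is contained in a member of $\cP$;
\item[(ii)] every member of $\cP$ has diameter at most $n^2r_\tau^{11}$;
\item[(iii)] for $0\leq i\leq\tau$, every ball of radius $r_i/4$ meets at most $r_i^{14}$ members of $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i=\tau,\tau-1,\dots,0$, we define a coloring $c_i$ of $\Z^n$ with at most $r_i^5$ colors and a labeling $\lambda_i$ of $\Z^n$ that is constant on the $r_i$-clusters of $c_i$.

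Let $c_\tau$ be the coloring of Fact~\ref{fact:grid} at scale $r_\tau$. It has at most $n+1\leq r_\tau^5$ colors. Let $\lambda_\tau(x)$ be the $r_\tau$-cluster that contains $x$.

Suppose that $c_{i+1}$ and $\lambda_{i+1}$ have been defined. The coloring $c_{i+1}$ has at most $r_{i+1}^5=r_i^{15}$ colors. Apply Proposition~\ref{prop:reduce} at scale $r_i$ to the splitting of Fact~\ref{fact:stagger} with $R=r_i^{18}$, coloring every $X_a$ by $c_{i+1}$. The result is $c_i$, which has at most $F(r_i)\leq r_i^5$ colors. If the $r_i$-cluster of $x$ has parent $(a,Q)$, let $\lambda_i(x)=(a,\mu)$, where $\mu$ is the value of $\lambda_{i+1}$ on $Q$. Then
\begin{equation}\label{eq:label}
\lambda_i(x)=(a,\mu)\quad\Longrightarrow\quad\dist\left(\varphi_a(x),\lambda_{i+1}^{-1}(\mu)\right)\leq r_{i+1}/8.
\end{equation}

We take the coloring $c_0$, and let $\cP$ consist of the nonempty fibers of $\lambda_0$. Property (i) holds by construction. For the other two properties we use the inequalities
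\[
r_0r_1\cdots r_{i-1}=r_0^{(3^i-1)/2}\leq r_i^{1/2}\qquad\text{and}\qquad r_1+\dots+r_i\leq2r_i.
\]

For (ii), let $D_\tau=n^2r_\tau$ and $D_i=r_i^{19}D_{i+1}$. We check by downward induction that the fibers of $\lambda_i$ have diameter at most $D_i$. For $i=\tau$ this is Fact~\ref{fact:grid}. For $i<\tau$, suppose that $\lambda_i(x)=\lambda_i(y)=(a,\mu)$. By \eqref{eq:label} and Fact~\ref{fact:stagger},
\[
\|x-y\|_1\leq r_i^{18}\left(D_{i+1}+r_{i+1}/4+n\right)\leq3r_i^{18}D_{i+1}\leq D_i.
\]
Finally, $D_0\leq n^2r_\tau\cdot r_\tau^{19/2}\leq n^2r_\tau^{11}$.

For (iii), let $\nu_i(t)$ be the largest number of values that $\lambda_i$ takes on a ball of radius $t$. In a ball of radius $r_i/2$, points with the same $c_i$-color lie in the same $r_i$-cluster. Hence $\nu_i(r_i/2)\leq r_i^5$. Each $\varphi_a$ is $1$-Lipschitz, so for $i<\tau$ the implication \eqref{eq:label} gives
\[
\nu_i(t)\leq r_i^{18}\,\nu_{i+1}(t+r_{i+1}/8).
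\]
Applying this inequality $i$ times, we obtain
\[
\nu_0(r_i/4)\leq(r_0\cdots r_{i-1})^{18}\,\nu_i\left(\frac{r_i}4+\frac{r_1+\dots+r_i}8\right)\leq r_i^9\,\nu_i(r_i/2)\leq r_i^{14}.\qedhere
\]
\end{proof}

\thmMain*
\begin{proof}
Apply Lemma~\ref{lem:tower} with $r_0=\max(r,r_*)$ and the least $\tau\geq1$ such that $r_\tau\geq n$. Then $r_\tau\leq\max(r_0,n)^3$. The coloring has at most $F(r_0)=O(r^4\ln^{10}r)$ colors. Every $r$-cluster lies in an $r_0$-cluster. By (i) and (ii), its diameter is at most $n^2\max(r_0,n)^{33}\leq(nr)^{O(1)}$.
\end{proof}

\thmPartition*
\begin{proof}
Apply Lemma~\ref{lem:tower} with $r_0=r_*$ and the least $\tau\geq1$ such that $r_\tau\geq\max(n,4T)$. By (ii), the members of $\cP$ have diameter at most $n^2\max(r_*,n,4T)^{33}\leq(2nT)^{O(1)}$. Given $t\in[0,T]$, let $i$ be the least index with $r_i\geq4t$. Then $i\leq\tau$ and $r_i\leq\max(r_*,(4t)^3)$. By (iii), a ball of radius $t$ meets at most $r_i^{14}\leq(t+2)^{O(1)}$ members.
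\end{proof}

\section{CAT(0) Cube Complexes}\label{sec:cube}

We use the following standard properties of a CAT(0) cube complex $X$; see \cite[Section~1]{Wright}. The distance between two vertices is the number of hyperplanes that separate them, and a geodesic crosses exactly these hyperplanes, once each. Any three vertices have a \emph{median}, which lies on a geodesic between each two of them. Every set $H'$ of hyperplanes determines a quotient of $X$. This quotient is a CAT(0) cube complex whose dimension is at most that of $X$, and the distance between the images of $x$ and $y$ is the number of hyperplanes in $H'$ that separate $x$ and $y$.

Given a base vertex $x_0$, a geodesic is \emph{inward} if each of its steps decreases the distance to $x_0$. We need the main theorem of \cite{Wright} and the coloring theorem at the end of Section~2 of that paper. Neither requires local finiteness.

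\begin{theorem}[Wright]\label{thm:wright}
Let $X$ be a CAT(0) cube complex of dimension at most $N$, where $N\geq1$, and fix a base vertex.
\begin{enumerate}
\item[(1)] The asymptotic dimension of $X$ is at most $N$. That is, $\kappa_r(X)\leq N+1$ for every $r$.
\item[(2)] The hyperplanes of $X$ can be partitioned into sets $H_1$ and $H_2$ so that an inward geodesic that crosses hyperplanes from only one of these sets has length at most $3^{N-1}N$.
\end{enumerate}
\end{theorem}

Call a map $\varphi$ between graphs \emph{coarsely injective} if there is a constant $B$ such that $\dist(x,y)\leq B(\dist(\varphi(x),\varphi(y))+1)$ for all $x,y$. The next lemma takes the place of Fact~\ref{fact:stagger}.

\begin{lemma}\label{lem:cubesplit}
Let $X$ be a CAT(0) cube complex of dimension at most $N$, and let $R$ be a power of two. Then $X$ has an $R$-splitting by coarsely injective maps into CAT(0) cube complexes of dimension at most $N$.
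\end{lemma}
\begin{proof}
Composing each map of an $R$-splitting with a $2$-splitting of its target gives a $2R$-splitting, and compositions of coarsely injective maps are coarsely injective. So it suffices to treat $R=2$.

Let $\varphi_1$ and $\varphi_2$ be the quotient maps for the sets $H_1$ and $H_2$ of Theorem~\ref{thm:wright}. They satisfy \eqref{eq:split} with equality. Fix $a\in\{1,2\}$ and vertices $x,y$, and let $p=\dist(\varphi_a(x),\varphi_a(y))$. Let $w$ be the median of $x$, $y$ and the base vertex. Geodesics from $x$ to $w$ and from $y$ to $w$ are inward, and together they form a geodesic between $x$ and $y$. Exactly $p$ of their edges cross a hyperplane of $H_a$. Deleting these edges leaves at most $p+2$ inward geodesics, none of which crosses a hyperplane of $H_a$. Hence $\dist(x,y)\leq p+(p+2)3^{N-1}N$.
\end{proof}

\thmCube*
\begin{proof}
Fix $N\geq1$. Let $r_0$ be the least power of two that is at least $\max(r,r_*)$, let $r_{i+1}=r_i^3$, and choose $\tau\geq1$ with $r_\tau^5\geq N+1$. We show by downward induction on $i$ that every CAT(0) cube complex $X$ of dimension at most $N$ has $\kappa_{r_i}(X)\leq r_i^5$, and that $\kappa_{r_i}(X)\leq F(r_i)$ if $i<\tau$. For $i=\tau$, this follows from part (1) of Theorem~\ref{thm:wright}.

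Let $i<\tau$, and take the splitting of Lemma~\ref{lem:cubesplit} with $R=r_i^{18}$. By induction, each $X_a$ has a coloring with at most $r_i^{15}$ colors whose $r_{i+1}$-clusters are uniformly bounded. There are finitely many indices $a$. So one number $D$ bounds the diameters of all these clusters, and all the maps $\varphi_a$ are coarsely injective with one constant $B$. Proposition~\ref{prop:reduce} gives a coloring of $X$ with at most $F(r_i)\leq r_i^5$ colors whose $r_i$-clusters have diameter at most $B(D+r_{i+1}/4+1)$. This completes the induction.

We conclude that $\kappa_r(X)\leq\kappa_{r_0}(X)\leq F(r_0)=O(r^4\ln^{10}r)$.
\end{proof}

\section{Privacy with a Bounded Number of Random Bits}\label{sec:privacy}

We use the theorem of Knuth and Yao \cite{KY}: a distribution on a countable set whose entropy is $H$ bits can be sampled exactly with at most $H+2$ fair random bits in expectation.

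\thmPrivacy*
\begin{proof}
Let $\cP$ be the partition of Theorem~\ref{thm:partition} for $T=\lceil64n^2/\eps^2\rceil$, and let $C_0$ be the constant of that theorem. For $t\geq T$, a ball of radius $t$ has at most $(2t+1)^n\leq e^{2n\sqrt t}\leq e^{\eps t/4}$ points. So for every $t\geq0$, such a ball meets at most $(t+2)^{C_0}e^{\eps t/4}$ members of $\cP$. It follows that for every $x\in\Z^n$,
\begin{equation}\label{eq:S}
\sum_{P\in\cP}e^{-3\eps\dist(x,P)/8}\leq S,\qquad\text{where}\quad S=\sum_{t=0}^\infty(t+2)^{C_0}e^{-\eps t/8}\leq(2/\eps)^{O(1)}.
\end{equation}

Fix a point in each member of $\cP$. On input $x$, the map $M$ chooses a member $P$ with probability
\[
\frac{e^{-\eps\dist(x,P)/2}}{Z(x)},\qquad\text{where}\quad Z(x)=\sum_{P'\in\cP}e^{-\eps\dist(x,P')/2},
\]
and outputs the point fixed in $P$. The sum $Z(x)$ is finite by \eqref{eq:S}, and it is at least $1$ because $x$ belongs to some member. Moving $x$ by distance $1$ changes the numerator and the denominator by a factor of at most $e^{\eps/2}$ each. So $M$ is $\eps$-differentially private.

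Let $\Delta$ be the distance from $x$ to the chosen member. By Jensen's inequality and \eqref{eq:S},
\[
\frac\eps8\,\E\Delta\leq\ln\E e^{\eps\Delta/8}\leq\ln\frac S{Z(x)}.
\]
The entropy of the output, measured with natural logarithms, is therefore
\[
\ln Z(x)+\frac\eps2\,\E\Delta\leq4\ln S-3\ln Z(x)\leq4\ln S=O(\ln(2/\eps)).
\]
The theorem of Knuth and Yao gives the bound on the randomness complexity. For the error, we have
\[
\E\|M(x)-x\|_1\leq\E\Delta+(2nT)^{C_0}\leq\frac8\eps\ln S+(2nT)^{C_0}\leq(2n/\eps)^{O(1)}.\qedhere
\]
\end{proof}

\appendix
\section{Additional Facts}\label{sec:facts}

\factGap*
\begin{proof}
Let $w_i=\max_{j\neq i}(b_j+\xi_j)-b_i$, which is independent of $\xi_i$. The standard Gaussian density $\phi$ satisfies $\phi(z+\delta)\geq e^{-A\delta-\delta^2/2}\phi(z)$ for $z\leq A$. Conditioning on $w_i$ and integrating over $z\in(w_i,A]$ gives
\[
\Pr[\xi_i>w_i+\delta]\geq e^{-A\delta-\delta^2/2}\Pr[w_i<\xi_i\leq A].
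\]
We sum this over $i$. The events on the left are disjoint, and their union is the event in the statement. Up to a null set, the events on the right cover the event that $\xi_i\leq A$ for all $i$. That event has probability at least $1-me^{-A^2/2}$.
\end{proof}

\factGrid*
\begin{proof}
For $j\in\{0,\dots,n\}$, let $I_j$ be the set of integers $z$ with $\lfloor z/r\rfloor\equiv j\pmod{n+1}$. These $n+1$ sets are disjoint, so for every $x\in\Z^n$ one of them contains no coordinate of $x$. Color $x$ with the least such $j$. The set $I_j$ consists of blocks of $r$ consecutive integers, separated by gaps of $nr$ consecutive integers. Points in different gaps are at distance at least $r+1$. So along an $r$-path of color $j$ each coordinate stays in one gap, and the $r$-clusters have diameter at most $n\cdot nr$.
\end{proof}

\end{document}
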